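\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\betac}{\beta_{\mathrm c}}
\newcommand{\uvec}{\mathbf{u}}
\newcommand{\eone}{\vec e_1}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\W}{\mathsf{W}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\Ev}{\mathfrak{E}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
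\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Sharp asymptotics of even-even correlations in the Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For ferromagnetic Ising models on $\Z^d$, $d\ge2$, and every $\beta<\betac$, we find the exact leading asymptotics of $\cov(\sigma_A,\sigma_{B+x})$ as $x\to\infty$, when $|A|$ and $|B|$ are even. Ott and Velenik had determined this covariance up to multiplicative constants for finite-range interactions. We prove that the amplitude exists, is analytic in the direction, and is the product of a factor depending on $A$ and a factor depending on $B$. The result extends to exponentially decaying interactions under a no-saturation condition, which cannot be omitted.
\end{abstract}

\maketitle

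\section{Introduction and results}

Let $d\ge2$. We study the Ising model on $\Z^d$ with formal Hamiltonian $-\sum_{\{i,j\}}J_{j-i}\sigma_i\sigma_j$, where $J_0=0$, under the following assumptions:
\begin{itemize}
\item ferromagnetism: $J_x\ge0$;
\item reflection symmetry: $J_x$ is even in each coordinate of $x$;
\item exponential decay: $J_x\le Ce^{-c\norm x}$ for some $c,C>0$;
\item irreducibility: $J_x>0$ when $\norm x=1$.
\end{itemize}
Here $\norm\cdot$ is the Euclidean norm, and we write $\hat x=x/\norm x$. Throughout, $0<\beta<\betac$ is fixed, $\bk\cdot$ is the unique Gibbs state and $G(x)=\bk{\sigma_0\sigma_x}$. By the GKS inequalities, the inverse correlation length $\xi(x)=-\lim_n\frac1n\log G([nx])$ exists and $G(x)\le e^{-\xi(x)}$. It is a norm, by finiteness of the susceptibility \cite{ABF} and Simon's inequality \cite{Simon}; see also \cite{AOV}.

Local functions are linear combinations of the products $\sigma_A=\prod_{i\in A}\sigma_i$, so their correlations are determined by the covariances $\cov(\sigma_A,\sigma_{B+x})$. These vanish unless $|A|$ and $|B|$ have the same parity.

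\subsection*{Odd-odd correlations}
For finite-range interactions, Campanino, Ioffe and Velenik \cite{CIV03,CIV04} proved that odd-odd correlations are asymptotic to a direction-dependent multiple of $\norm x^{-(d-1)/2}e^{-\xi(x)}$. This is the Ornstein--Zernike (OZ) law. It can fail for exponentially decaying interactions, when the decay of $G$ is dictated by that of $J$ \cite{AIOV}. To exclude this \emph{saturation}, set
\[
\calW=\{t\in\R^d: t\cdot x\le\xi(x)\ \forall x\},\qquad
\calD=\operatorname{int}\Bigl\{t\in\R^d:\sum_xJ_xe^{t\cdot x}<\infty\Bigr\},
\]
and let $\calU$ be the set of unit vectors $\uvec$ such that $t\cdot\uvec=\xi(\uvec)$ for some $t\in\partial\calW\cap\calD$. Aoun, Ott and Velenik \cite{AOV} established the OZ law for $G$ under a no-saturation assumption of this kind. If $J$ has finite range, or decays faster than every exponential, then $\calU$ is the whole sphere.

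\subsection*{Even-even correlations}
Define
\[
\Xi(n)=\begin{cases}n^2&d=2,\\(n\log n)^2&d=3,\\n^{d-1}&d\ge4,\end{cases}
\qquad
\varepsilon_d(n)=\begin{cases}1/n&d\text{ even},\\1/\log n&d=3,\\(\log n)/n&d\ge5\text{ odd}.\end{cases}
\]
The prefactor $1/\Xi$ was predicted by Polyakov \cite{Polyakov}. For energy correlations in the planar nearest-neighbor model it follows from exact computations \cite{Stephenson,Hecht}, and sharp asymptotics at small $\beta$ were derived in \cite{BF,MZ,BMP}. In the full range $\beta<\betac$, the best result we know of is due to Ott and Velenik.

\begin{theorem}[\cite{OV}]\label{thm:OV}
Let $J$ have finite range, let $A,B$ be nonempty finite sets of even cardinality and let $\uvec$ be a unit vector. Then $\Xi(n)e^{2n\xi(\uvec)}\cov(\sigma_A,\sigma_{B+[n\uvec]})$ stays between two positive constants for large $n$.
\end{theorem}

The first two open problems in \cite{OV}, repeated in the survey \cite{OVsurvey}, ask for sharp asymptotics and for an extension to infinite range. A related sharp result, for two disjoint clusters in planar Bernoulli percolation, is proved in \cite{CIL}; see also \cite{DAlimonte} for planar FK clusters. Our theorem solves the first problem, and the second one in all directions of $\calU$.

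\begin{theorem}\label{thm:main}
Let $d\ge2$ and $0<\beta<\betac$. The set $\calU$ is open in the unit sphere. There are real-analytic functions $\Psi_A:\calU\to(0,\infty)$, indexed by the nonempty finite sets $A\subset\Z^d$ of even cardinality, such that, for any two such sets,
\[
\cov(\sigma_A,\sigma_{B+x})=\Psi_A(\hat x)\,\Psi_B(-\hat x)\,\frac{e^{-2\xi(x)}}{\Xi(\norm x)}\,\bigl(1+O(\varepsilon_d(\norm x))\bigr)
\]
as $\norm x\to\infty$, uniformly for $\hat x$ in compact subsets of $\calU$. For finite-range or superexponentially decaying $J$, this holds uniformly over all directions.
\end{theorem}

\begin{remark}
Unlike two-sided bounds, the theorem passes to linear combinations. For a spin-flip invariant local function $f=\sum_A\hat f_A\sigma_A$, put $\Psi_f=\sum_{A\ne\varnothing}\hat f_A\Psi_A$. If $g$ is another such function, the covariance of $f$ with the translate of $g$ by $x$ is
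\[
\bigl(\Psi_f(\hat x)\Psi_g(-\hat x)+O(\varepsilon_d(\norm x))\bigr)e^{-2\xi(x)}/\Xi(\norm x).
\]
\end{remark}

\begin{remark}\label{rem:sat}
Exponential decay of $J$ alone does not suffice, even for Theorem~\ref{thm:OV}. Following \cite{AIOV}, take $J_x=\norm x^{-\alpha}e^{-\norm x}$ with $\alpha>d$. The function $\bar J=J+\delta_0$ satisfies $\bar J*\bar J\le C\bar J$. Hence $\tanh(\beta J)\le G\le\sum_k(\beta J)^{*k}\le C\bar J$ for small $\beta$, and $\xi=\norm\cdot$. By \eqref{eq:Leb} below, the covariance is then $O(\norm x^{-2\alpha}e^{-2\xi(x)})$ when $|A|=|B|=2$.
\end{remark}

\subsection*{Heuristics and scheme of the proof}
In the double random-current representation, the covariance is exactly the weight of the configurations in which at least two disjoint clusters each contain an odd number of points of $A$. One may picture two identical particles traveling from $A$ to $B+x$. They have a hard core, but they also attract each other through the surrounding currents. Unless this attraction binds them, or is on the verge of doing so, they should meet only near their endpoints. The two ends should then contribute separate factors.

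We follow the suggestion, made in \cite{OV}, of developing an OZ theory for the double current itself; the model in a magnetic field was treated in this spirit in \cite{Ott}. In Section~\ref{sec:gap} we show that the pair of clusters can be cut along hyperplanes into small pieces whose weights factorize exactly. In Section~\ref{sec:RW} we identify the resulting kernel as a localized perturbation of two independent directed walks. The perturbation is neither small nor of a definite sign. In Section~\ref{sec:prop} we nevertheless rule out bound states and threshold resonances: if there were one, allowing the clusters to touch would produce more weight than a product of two two-point functions. A resolvent expansion, prepared in Appendix~\ref{app:RW}, then gives the asymptotics. Theorem~\ref{thm:OV} is not used.

Several ingredients adapt known ideas. Renewal along hyperplanes goes back to \cite{CC}. The control of the backbone is a version of the coarse-graining of \cite{CI,CIV03,AOV}, and the counting of local modifications is in the spirit of Kesten's pattern theorem \cite{Kesten}. Exact factorizations of exponentially mixing weights appear in \cite{OVdefect,AOV}. Threshold expansions of resolvents are classical \cite{JK}, and weakly interacting two-particle operators are analyzed in \cite{MZ,BMP}.

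\subsection*{Open problems}
We do not determine the asymptotics in directions outside $\calU$, where Remark~\ref{rem:sat} shows that they depend on the tail of $J$. Nor do we find the leading term when $\Psi_f$ vanishes. The proof relies on the switching lemma, so the questions of \cite{OV} about Potts models are not addressed.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The graphical representations}

Positive constants $c,C$ may change from line to line. An \emph{edge} is a pair $e=\{i,j\}$ with $J_e=J_{j-i}>0$, and $E_\Lambda$ is the set of edges inside $\Lambda$. For a finite edge set $E$, the state with free boundary condition is $\bk\cdot_E$. For any couplings between $0$ and $J$, the GKS and Lebowitz \cite{Lebowitz} inequalities give
\begin{equation}\label{eq:Leb}
0\le\cov(\sigma_a\sigma_b,\sigma_{a'}\sigma_{b'})\le G(a-a')G(b-b')+G(a-b')G(b-a').
\end{equation}

\subsubsection{Random-current representation}
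A current $m\in\Z_{\ge0}^E$ has weight $\mathrm w(m)=\prod_e(\beta J_e)^{m_e}/m_e!$. Its \emph{trace} is the set of edges with $m_e>0$, and $\partial m$ is the set of vertices of odd degree. With $Z(E)=\sum_{\partial m=\varnothing}\mathrm w(m)$, one has $Z(E)\bk{\sigma_S}_E=\sum_{\partial m=S}\mathrm w(m)$; see \cite{Aizenman}.

\begin{lemma}\label{lem:mix}
For $F,F'\subset E$,
\[
0\le\log\frac{Z(E)\,Z(E\setminus(F\cup F'))}{Z(E\setminus F)\,Z(E\setminus F')}\le C\sum_{e\in F,\,e'\in F'}e^{-c\operatorname{diam}(e\cup e')}.
\]
\end{lemma}
\begin{proof}
Multiply the couplings in $F$ by $s$, and then those in $F'$ by $s'$. The logarithm is the integral of $\partial_s\partial_{s'}\log Z$ over $[0,1]^2$. This derivative is nonnegative and at most $\beta\sum_{e\in F\cap F'}J_e+\beta^2\sum_{e\in F,e'\in F'}J_eJ_{e'}\cov(\sigma_e,\sigma_{e'})$. Now use \eqref{eq:Leb}.
\end{proof}

For finite $V\subset\Z^d$, the ratio $Z(E_{\Lambda\setminus V})/Z(E_\Lambda)$ is the expectation of $\exp(-\beta\sum_{e\cap V\neq\varnothing}J_e\sigma_e)$. Its square $\zeta_\Lambda(V)$ therefore has a limit $\zeta(V)$ as $\Lambda\uparrow\Z^d$. For disjoint $V,T,T'$, we have $e^{-C|T|}\le\zeta(V\cup T)/\zeta(V)\le1$ and, by Lemma~\ref{lem:mix},
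\begin{equation}\label{eq:zeta}
0\le\log\frac{\zeta(V)\,\zeta(V\cup T\cup T')}{\zeta(V\cup T)\,\zeta(V\cup T')}\le C\sum_{v\in T,\,v'\in T'}e^{-c\norm{v-v'}}.
\end{equation}

Let $S$ be a family of an even number of points, called \emph{sources}. Sources are always counted with multiplicity. A \emph{polymer} with sources $S$ is a pair $P=(V,m)$, where $V\supset S$ is finite, $m$ is a current on $E_V$ with $\partial m=S$ modulo $2$, and every connected component contains a source. Components refer to the trace of $m$ on the vertex set $V$, and $\mathrm{cc}(P)$ is their number. Let $\calP_S$ be the set of these polymers, and define a measure on it by
\[
\W(P)=2^{\mathrm{cc}(P)-|V|}\,\zeta(V)\prod_e\frac{(2\beta J_e)^{m_e}}{m_e!}.
\]
Write $\W_\Lambda$ when $V\subset\Lambda$ and $\zeta$ is replaced by $\zeta_\Lambda$. Let $\Ev_{S'}$ be the event that each component contains an even number of points of $S'$.

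\begin{lemma}\label{lem:switch}
Let $S$ be the union of two even families $S'$ and $S''$.
\begin{enumerate}
\item[(i)] $\W(\calP_S\cap\Ev_{S'})=\bk{\sigma_{S'}}\bk{\sigma_{S''}}$. Hence $\W(\calP_S)=\bk{\sigma_S}$ and $\W(\calP_S\setminus\Ev_{S'})=\cov(\sigma_{S'},\sigma_{S''})$.
\item[(ii)] The polymers of $\calP_{\{a,b\}}$ containing $v$ have weight $G(v-a)G(b-v)$.
\item[(iii)] For $P'\in\calP_{S'}$, the sum of $\W(P'\cup P'')$ over the $P''\in\calP_{S''}$ that share no vertex with $P'$ is at most $\W(P')\bk{\sigma_{S''}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
This is the switching lemma. View a current $m$ with $\partial m=S$ as a multigraph on a box $\Lambda$. The pairs $(m_1,m_2)$ with sum $m$ and $\partial m_1=S'$ have total weight $\mathrm w(m)$ times the number of subgraphs of $m$ with boundary $S'$. That number is $2^{\sum_em_e-|\Lambda|+\mathrm{cc}(m)}$ on $\Ev_{S'}$ and $0$ otherwise. The weight factorizes over components. If those meeting $S$ have vertex set $V$, the others sum to $Z(E_{\Lambda\setminus V})^2$. This proves (i) for $\W_\Lambda$.

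Taking instead $\partial m_1=\{a,v\}$ with $a\in S$, we find that the polymers connecting $a$ to $v$ have $\W_\Lambda$-weight $\bk{\sigma_a\sigma_v}_{E_\Lambda}\bk{\sigma_a\sigma_v\sigma_S}_{E_\Lambda}\le G(v-a)$. This gives (ii) in $\Lambda$, and the tightness needed to let $\Lambda\uparrow\Z^d$. Finally, if $V'$ is the vertex set of $P'$, the finite-volume sum in (iii) is $\W_\Lambda(P')\bk{\sigma_{S''}}_{E_{\Lambda\setminus V'}}$ or $0$. Apply GKS and Fatou's lemma.
\end{proof}

By giving the values $1$ and $2$ to the edges of a finite tree, one can realize any even set of its vertices as sources. We shall modify polymers in this way, at the following cost.

\begin{lemma}\label{lem:FE}
Let $P^*=(V^*,m^*)$ be a polymer, $Q\subset V^*$ and $F\subset E_Q$. Suppose that, on $F$, the current $m^*$ is at most $2$ and uses only nearest-neighbor edges. Then the polymers $(V,m)\in\calP_S$ with $V\cup Q=V^*$ and $m=m^*$ off $F$ have total weight at most $2^{|S|}e^{C|Q|}\W(P^*)$.
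\end{lemma}
\begin{proof}
There are at most $2^{|Q|}$ choices of $V$. For each, $2^{-|V|}\zeta(V)\le e^{C|Q|}2^{-|V^*|}\zeta(V^*)$, and there are at most $|S|$ components. The edge factors on $F$ sum to at most $e^{C|Q|}$, while for $m^*$ their product is at least $e^{-C|Q|}$.
\end{proof}

\subsubsection{High-temperature representation}
Put $\tau^\eta=\prod_{e\in\eta}\tanh(\beta J_e)$ and $\calZ(E)=\sum_{\eta\subset E,\,\partial\eta=\varnothing}\tau^\eta=Z(E)/\prod_{e\in E}\cosh(\beta J_e)$. For a random current with prescribed sources, the set $\eta$ of edges with odd value has law proportional to $\tau^\eta$. The trace is distributed as the union of $\eta$ and an independent percolation with parameters $1-1/\cosh(\beta J_e)$.

Order the edges. If $\partial\eta=\{a,b\}$, the \emph{backbone} $\gamma$ starts at $a$, always takes the first unused edge of $\eta$ at the current vertex, and stops on reaching $b$. Let $[\gamma]$ be the set of edges inspected. The law of $\gamma$ is proportional to $\rho_E(\gamma)=\tau^\gamma\calZ(E\setminus[\gamma])/\calZ(E)$. Given $\gamma$, the set $\eta\setminus\gamma$ is a sourceless configuration on $E\setminus[\gamma]$. Under concatenation, $\rho_E(\gamma\circ\gamma')=\rho_E(\gamma)\rho_{E\setminus[\gamma]}(\gamma')$.

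The backbones from $a$ to $b$ have total $\rho_E$-weight $\bk{\sigma_a\sigma_b}_E\le G(b-a)$. The explorations from $a$ stopped on making a given step $y\to y'$ have total weight at most $G(y-a)\beta J_{y'-y}$. Indeed, a pair $(\gamma,\eta')$ with $\eta'$ sourceless in $E\setminus[\gamma]$ can be recovered from $(\gamma\cup\eta')\setminus\{\{y,y'\}\}$, which has sources $a,y$. Splitting at successive stopping times now gives the usual chain rule. The backbones from $y_0'$ to $y_{k+1}$ that visit $y_1,y_1',\dots,y_k,y_k'$ in this order, with $y_i\to y_i'$ a single step for $i\in I$, have total weight at most
\begin{equation}\label{eq:chain}
\prod_{i=0}^kG(y_{i+1}-y_i')\prod_{i\in I}\beta J_{y_i'-y_i}\prod_{i\in\{1,\dots,k\}\setminus I}G(y_i'-y_i).
\end{equation}

\subsection{Notations, conventions}

Fix $t\in\partial\calW\cap\calD$. Until Section~\ref{sec:end} we assume that
\begin{equation}\label{eq:H}
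t-s_0\eone\in\operatorname{int}\calW\quad\text{for some }s_0>0.
\end{equation}
We shall see there that this is only a choice of coordinates. The sum $\chi(t')=\sum_xe^{t'\cdot x}G(x)$ is finite in $\operatorname{int}\calW$ and infinite outside $\calW$. For some $c_0>0$,
\begin{equation}\label{eq:tilt}
e^{t\cdot y}G(y)\le\min\bigl(1,e^{s_0y_1-2c_0\norm y}\bigr),\qquad e^{t\cdot y}J_y\le Ce^{-c_0\norm y}.
\end{equation}
Put $\delta=c_0/s_0$. Outside the convex cone $\calY=\{y:y_1\ge\delta\norm y\}$ we have $e^{t\cdot y}G(y)\le e^{-c_0\norm y}$.

Let $D=d-1$ and write $x=(x_1,x^\perp)\in\Z\times\Z^D$. \emph{Layer} $k$ is $\{x_1=k\}$, and \emph{level} $k$ is the hyperplane $\{x_1=k+\frac12\}$. Fix an integer $r_0\ge0$. A family $S$ is \emph{of type $(a,b)$} if it consists of an odd subset of $a+[-r_0,r_0]^d$ and an odd subset of $b+[-r_0,r_0]^d$. By GKS,
\begin{equation}\label{eq:type}
\bk{\sigma_S}\le CG(b-a).
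\end{equation}
If $a_1=0$ and $b_1=n$, a polymer of $\calP_S$ sends an odd total current across each level in $[r_0,n-r_0)$. Constants may depend on $\beta,J,t,r_0$, but not on $a,b$.

\subsection{Separation of masses}\label{sec:gap}

\subsubsection{Narrow levels}
Level $k$ is \emph{$M$-narrow} for a polymer $(V,m)$ if there is a point $o$ in layer $k$ such that
\begin{enumerate}
\item[(a)] $\norm{v-o}\le M(1+|v_1-k|)$ for all $v\in V$;
\item[(b)] every edge of the trace that crosses level $k$ has both ends within distance $M$ of $o$.
\end{enumerate}

\begin{lemma}\label{lem:narrow}
There is an integer $M\ge1$ with the following property. Let $S$ be of type $(a,b)$, with $a_1=0$ and $b_1=n>2r_0$. The polymers of $\calP_S$ for which more than $n/4$ levels in $[0,n)$ are not $M$-narrow have weight at most $Ce^{-t\cdot(b-a)-cn}$.
\end{lemma}
\begin{proof}
Choose nearest-neighbor spanning trees of the two cubes around $a$ and $b$. Reset the current on them to $1$ or $2$, so that the sources become $\{a,b\}$. The graph only grows, so no level becomes narrow. By Lemma~\ref{lem:FE} and translation, we may thus assume $S=\{0,x\}$ with $x_1=n$.

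By Fatou's lemma it suffices to work in a large box $\Lambda$, with $E=E_\Lambda$. There $\W_\Lambda/\bk{\sigma_0\sigma_x}_E$ is the law of the component of $0$ in the sum of two independent currents, with sources $\{0,x\}$ and $\varnothing$. Realize its trace as $\eta_1\cup\eta_2\cup\omega$, with $\omega$ the union of the two percolations. Let $\gamma$ be the backbone of $\eta_1$, and put $\mathcal H=(\eta_1\setminus\gamma)\cup\eta_2\cup\omega$. Let $\epsilon=1/100$.

\smallskip\noindent\emph{Step 1: the backbone.}
The \emph{size} of a segment of $\gamma$ from $y$ to $y'$ is $\norm{y'-y}$. The segment is \emph{bad} if its size is at least $L$, and either it is a single edge or $y'-y\notin\calY$. Call $\gamma$ \emph{good} if every family of edge-disjoint bad segments has total size at most $\epsilon n$. Take $s=\min(s_0,c_0\epsilon/4)$. By \eqref{eq:chain} and \eqref{eq:tilt},
\[
e^{t\cdot x}\sum_{\gamma\text{ not good}}\rho_E(\gamma)\le e^{sn-c_0\epsilon n/2}\sum_{k\ge1}\chi(t-s\eone)^{k+1}\Bigl(C\sum_{\norm y\ge L}e^{(s-c_0/2)\norm y}\Bigr)^k .
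\]
Fix $L\ge2$ so large that the series converges. The right side is then at most $Ce^{-cn}$.

Let $\gamma$ be good. It has at most $Cn$ vertices. To see this, mark $0$, and then repeatedly the first vertex at distance at least $L$ from the last mark. The increments outside $\calY$ have total size at most $\epsilon n$, and each of the others advances by at least $\delta L$. So there are $O(n)$ marks, and every vertex is within distance $L$ of one.

Next, there are balls centered on $\gamma$, of total radius at most $4\epsilon n$, such that each edge of each bad segment lies in one of them. Indeed, a minimal family of bad segments covering these edges splits into two families of edge-disjoint segments. Consider one such segment, from $y$ to $y'$. Let $v$ be its vertex farthest from $y$, and $\varrho=\norm{v-y}$. If $\varrho>2\norm{y'-y}$, then $v-y$ and $y'-v$ both have norm at least $\varrho/2\ge L$, and by convexity one of them is outside $\calY$. So in every case the segment contains a bad segment of size at least $\varrho/2$. The radii $\varrho$ thus sum to at most $2\epsilon n$ in each family.

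\smallskip\noindent\emph{Step 2: the rest of the cluster.}
Condition on a good $\gamma$, and let $L'\ge L$. Let $N$ be the set of vertices within distance $L'$ of a vertex of $\gamma$. Let $F$ be the set of edges that are longer than $L'$ or have an end outside $N$. Call an edge set \emph{tame} if there are balls centered in $N$, of total radius at most $\epsilon n$, such that each component that meets $N$ and has diameter above $L'$ lies in one of them. Subsets of tame sets are tame.

Consider first the sum of two independent sourceless currents on $E$. Reveal successively the components of the vertices $v\in N$ not yet discovered. At each stage, what remains is a pair of sourceless currents on a smaller graph. By the finite-volume form of Lemma~\ref{lem:switch}(ii), $v$ is connected to $v'$ with conditional probability at most $G(v-v')^2$. The radii $\varrho_v$ of these components around $v$ therefore have uniform conditional exponential tails, and
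\[
\mathbb E\exp\Bigl(c\sum_v\varrho_v\mathbf 1_{\{\varrho_v>L'/2\}}\Bigr)\le\exp\bigl(C|N|e^{-cL'}\bigr).
\]
So this trace is tame except with probability $\exp(C|N|e^{-cL'}-c\epsilon n)$.

A sourceless high-temperature configuration on $E'\subset E$ meets $F$ in a given set $H\subset E'\cap F$ with probability $\tau^H\bk{\sigma_{\partial H}}_{E'\setminus F}\,\calZ(E'\setminus F)/\calZ(E')$. Compare $E'=E\setminus[\gamma]$ with $E'=E$. By GKS, the ratio of the two probabilities is at most
\[
\frac{\calZ(E)\,\calZ(E\setminus(F\cup[\gamma]))}{\calZ(E\setminus F)\,\calZ(E\setminus[\gamma])}\le\exp\bigl(Cne^{-cL'}\bigr).
\]
Here we used that replacing $\calZ$ by $Z$ can only increase the quotient, and then Lemma~\ref{lem:mix}, in which all diameters exceed $L'$. Since $|N|\le C(L')^dn$, we can fix $L'$ so that $\mathcal H\cap F$ is tame with conditional probability at least $1-e^{-cn}$.

\smallskip\noindent\emph{Step 3: geometry.}
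Suppose that $\gamma$ is good and $\mathcal H\cap F$ is tame. We have balls centered in $N$, with radii at least $1$ and of total radius at most $5\epsilon n$. A vertex of the polymer outside $N$ is joined to $N$ in $\mathcal H\cap F$. Hence every vertex of the polymer lies in a ball or within distance $2L'$ of $\gamma$, and every edge longer than $L'$ lies in a ball.

For each ball, of center $z$ and radius $\varrho$, discard the levels with $|k-z_1|\le2\varrho$. At most $25\epsilon n=n/4$ levels are discarded. Let $k\in[0,n)$ be another level. No edge crossing it lies in a ball, so these edges have length at most $L'$. One of them, $e$, belongs to $\gamma$, and it lies in no bad segment. Let $o$ be the projection on layer $k$ of an end of $e$.

Each vertex $v$ of $\gamma$ is joined to an end $o'$ of $e$ by a segment containing $e$. Thus $\norm{v-o'}<L$ or $\pm(v-o')\in\calY$. This gives (a), for some $M$, at all points within distance $2L'$ of $\gamma$, including the centers of the balls. If $v$ lies in a ball of center $z$ and radius $\varrho$, then $|v_1-k|\ge|z_1-k|/2\ge\varrho$. So (a) holds at $v$ with a larger $M$. Since crossing edges are short, (b) follows after increasing $M$ once more.
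\end{proof}

\subsubsection{Cuts}
Let $V_i$ and $V_{[i,j]}$ be the parts of $V$ in layer $i$ and in layers $i,\dots,j$. For $i<j$, set
\[
\Phi_{ij}=\log\frac{\zeta(V_{[i,j]})\,\zeta(V_{[i+1,j-1]})}{\zeta(V_{[i,j-1]})\,\zeta(V_{[i+1,j]})}.
\]
It depends only on $V_{[i,j]}$, and vanishes if $V_i$ or $V_j$ is empty. By telescoping and \eqref{eq:zeta},
\begin{equation}\label{eq:Phi}
\zeta(V)=\prod_i\zeta(V_i)\prod_{i<j}e^{\Phi_{ij}},\qquad0\le\Phi_{ij}\le C|V_i|e^{-c(j-i)}.
\end{equation}
A \emph{decorated polymer} is a polymer together with a set $\Gamma$ of pairs $i<j$, called \emph{links}. Its weight is obtained from $\W$ by replacing $\zeta(V)$ with $\prod_i\zeta(V_i)\prod_{(i,j)\in\Gamma}(e^{\Phi_{ij}}-1)$. In other words, given the polymer, links are present independently with probabilities $1-e^{-\Phi_{ij}}$. The link $(i,j)$ \emph{spans} the levels $k\in[i,j)$.

We treat $\nu=1$ and $\nu=2$ clusters together. A level is a \emph{bottleneck} if the trace crosses it by exactly $\nu$ edges, each a nearest-neighbor edge with current $1$. A \emph{cut} is a bottleneck spanned by no link.

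\begin{proposition}\label{pro:gap}
Let $\nu\in\{1,2\}$ and $n\ge0$. For $i\le\nu$, let $S^i$ be of type $(a^i,b^i)$, with $a^i_1=0$ and $b^i_1=n$. Consider the decorated polymers that are vertex-disjoint unions of polymers $P^i\in\calP_{S^i}$ and have no cut in $[r_0,n-r_0)$. Their total weight is at most
\[
C\prod_{i\le\nu}e^{-t\cdot(b^i-a^i)-c\norm{b^i-a^i}}.
\]
\end{proposition}
\begin{proof}
Let $S$ be the union of the $S^i$, and multiply all weights by $\prod_ie^{t\cdot(b^i-a^i)}$. Our polymers belong to $\calP_S\cap\Ev_{S^1}$. By Lemma~\ref{lem:switch}(i), \eqref{eq:tilt} and \eqref{eq:type}, this set has weight at most $C\prod_i\min(1,e^{s_0n-2c_0\norm{b^i-a^i}})$. Taking a weighted geometric mean, we see that it suffices to prove the bound $Ce^{-cn}$ for large $n$. By Lemmas~\ref{lem:narrow} and~\ref{lem:switch}(iii), we may assume that at least $n/2$ levels in $[0,n)$ are $M$-narrow for every $P^i$.

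\smallskip\noindent\emph{Step 1: many bottlenecks.}
For each such $P=\bigcup_iP^i$, select $N=\lfloor c_1n\rfloor$ of these levels, at distance more than $10M+r_0$ from one another and from $0$ and $n$. At a selected level $k$, take the cubes $o^i+[-M,M]^d$ given by narrowness. If $\nu=2$ and they meet, replace them by the single cube $o^1+[-3M,3M]^d$. The current crossing level $k$ inside a cube is even in the merged case and odd otherwise.

The \emph{surgery} at $k$ is as follows. Erase the current on all edges inside each cube. Put current $1$ on one nearest-neighbor edge crossing level $k$ in each cube, or on two such edges in a merged cube. Then put values $1$ or $2$ on a nearest-neighbor spanning tree of each half of each cube, so as to restore the original sources. The parity just noted makes this possible. Add the vertices of the cubes to $V$.

Perform the surgery at a set $I$ of selected levels, and call the result $P^*=(V^*,m^*)$. Each cube is now connected and meets $P$, so no connection is lost, and $P^*\in\calP_S\cap\Ev_{S^1}$. We do not need $P^*$ to be a disjoint union. Each $k\in I$ is a bottleneck of $P^*$. By (a), there is $M_1$, depending only on $M$ and $d$, such that
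\[
|V^*_{k+l}|\le M_1(1+|l|)^{D}\qquad\text{for all }l\in\Z .
\]
Call a bottleneck in $[r_0,n-r_0)$ \emph{regular} if it has this property.

Let $\mathcal N$ be the set of our polymers $P$ that have fewer than $c_2n$ regular bottlenecks. Let $P\in\mathcal N$ and $|I|=j\ge1$. A regular bottleneck of $P^*$ at distance more than $3M$ from $I$ is also one for $P$. Thus $P^*$ has at most $c_2n+(6M+1)j$ regular bottlenecks, and $I$ is a subset of them. Given $P^*$ and $I$, there are at most $C^j$ choices for the cubes, since each contains a crossing edge. Lemma~\ref{lem:FE} now gives
\[
\binom Nj\W(\mathcal N)\le2^{c_2n}C_1^j\,\W(\calP_S\cap\Ev_{S^1}),
\]
with $C_1\ge1$ independent of $c_2$. For $j=\lfloor N/(2C_1)\rfloor$ we have $\binom Nj\ge(2C_1)^j$. So $\mathcal N$ has weight at most $Ce^{-cn}$ if $c_2$ is small.

\smallskip\noindent\emph{Step 2: the links.}
Fix a polymer with at least $c_2n$ regular bottlenecks. Choose $N'\ge c_2n/T$ of them at mutual distances at least $T$. By \eqref{eq:Phi}, each chosen level $k$ satisfies $\sum_{i\le k<j}\Phi_{ij}e^{c_3(j-i)}\le C$ for some $c_3>0$. Let $q_{ij}$ be the number of chosen levels spanned by $(i,j)$. Let $X$ be the sum of $q_{ij}$ over the links that are present and have $q_{ij}\ge2$. Such links satisfy $j-i\ge q_{ij}T/2\ge T$. For a large fixed $T$,
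\[
\mathbb Ee^X\le\exp\Bigl(\sum_{q_{ij}\ge2}\Phi_{ij}e^{q_{ij}}\Bigr)\le\exp\bigl(CN'e^{-c_3T/2}\bigr)\le e^{N'/4}.
\]
Except with probability $e^{-N'/4}$, these links leave at least $N'/2$ chosen levels unspanned. Each of those levels also escapes the links with $q_{ij}=1$, independently and with probability at least $e^{-C}$. Hence there is no cut with probability at most $Ce^{-cn}$.
\end{proof}

\subsection{Reduction to directed random walks}\label{sec:RW}

Suppose that the $\nu$ edges of a cut lie in distinct components. Deleting one removes a factor $2\beta J_{\eone}$ and creates one more component, and no link spans the cut. The weight of the decorated polymer is therefore $(\beta J_{\eone})^\nu$ times the product of the weights of its two sides. The ends of the deleted edges become sources.

A \emph{strand} of length $\ell\ge1$ from $y\in\Z^D$ to $z\in\Z^D$ is a polymer with sources $(1,y),(\ell,z)$ contained in layers $1,\dots,\ell$. We attach to it the extra factor $\beta J_{\eone}e^{t\cdot(\ell,z-y)}$. With these factors included, and for $\by=(y,y')$, $\bz=(z,z')$, define:
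\begin{itemize}
\item $u_\ell(z-y)$, the weight of all strands from $y$ to $z$, and $p_\ell(z-y)$, the part of it with no cut in $[1,\ell)$;
\item $U_\ell(\by,\bz)$, the weight of all disjoint unions of a strand from $y$ to $z$ and a strand from $y'$ to $z'$, and $K_\ell(\by,\bz)$, the part of it with no cut in $[1,\ell)$;
\item $K^0_\ell(\by,\bz)$, the product weight of the pairs of separately decorated strands with these endpoints, disjoint or not, that have no common cut in $[1,\ell)$.
\end{itemize}
Let $u_0$ and $U_0$ be identity kernels. Decomposing at cuts, with convolution in length and space, gives
\begin{equation}\label{eq:renewal}
u=\sum_{k\ge0}p^{*k},\qquad U=\sum_{k\ge0}K^{*k},\qquad(u_\ell\otimes u_\ell)_{\ell\ge0}=\sum_{k\ge0}(K^0)^{*k}.
\end{equation}
Write $G_t(x)=e^{t\cdot x}G(x)$. By Lemma~\ref{lem:switch}(i) and GKS,
\begin{equation}\label{eq:apriori}
u_\ell(z)\le CG_t(\ell,z),\qquad U_\ell(\by,\bz)\le CG_t(\ell,z-y)\,G_t(\ell,z'-y').
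\end{equation}

\subsubsection{One strand}
Set $\hat u_n(\theta)=\sum_zu_n(z)e^{\theta\cdot z}$.

\begin{lemma}\label{lem:one}
There are holomorphic functions $\kappa,\alpha$ near $0\in\mathbb C^D$, real on $\R^D$, with $\kappa(0)=0$, $\alpha(0)>0$ and $\nabla^2\kappa(0)$ positive definite, such that:
\begin{enumerate}
\item[(i)] near $t$, the boundary $\partial\calW$ consists of the points $t+(-\kappa(\theta),\theta)$ with $\theta$ real;
\item[(ii)] $\hat u_n(\theta)=\alpha(\theta)e^{n\kappa(\theta)}+O(e^{-cn})$ near $0$, and $\hat u_n(\theta)=O(e^{-cn})$ in a complex neighborhood of any compact subset of $i[-\pi,\pi]^D\setminus\{0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition~\ref{pro:gap}, $p$ has exponential tails. Decompose the polymers of $\calP_{\{0,x\}}$ at their first and last cuts in $[0,x_1)$. The same proposition, together with \eqref{eq:tilt} for $x_1\le0$, gives $G_t=g*u*g'+g''$, where $g,g',g''\ge0$ decay exponentially. Put $\hat p(v)=\sum p_\ell(z)e^{v\cdot(\ell,z)}$. In view of \eqref{eq:apriori}, for small real $v$ we have $\chi(t+v)<\infty$ if and only if $\hat p(v)<1$. As $\partial_1\hat p>0$, the boundary $\partial\calW$ is locally $t+\{\hat p=1\}$. In particular, $p$ is a probability distribution.

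Define $\kappa$ by $\hat p(-\kappa(\theta),\theta)=1$. Then $\nabla^2\kappa(0)$ is the covariance matrix of $z-\ell\nabla\kappa(0)$ under $p$, divided by the mean of $\ell$. Paths inside one layer show that $p_1(z)>0$ for all $z$, so this matrix is positive definite. Finally, $\sum_ne^{-sn}\hat u_n(\theta)=1/(1-\hat p(-s,\theta))$. For $\Re s\ge0$ and imaginary $\theta$, positivity of $p_1$ shows that the denominator vanishes only at $(0,0)$ modulo $2\pi i$. The zero $s=\kappa(\theta)$ is simple, and (ii) follows from the residue theorem.
\end{proof}

\subsubsection{Two strands}

\begin{lemma}\label{lem:two}
Put $\Delta=\ell+\norm{z-y}+\norm{z'-y'}$. Then
\[
K_\ell(\by,\bz)+K^0_\ell(\by,\bz)\le Ce^{-c\Delta},\qquad|K_\ell(\by,\bz)-K^0_\ell(\by,\bz)|\le Ce^{-c\Delta-c\norm{y'-y}}.
\]
\end{lemma}
\begin{proof}
The bound on $K$ is Proposition~\ref{pro:gap}. Let $\varrho=\norm{y'-y}$, and suppose that $\ell\le\delta\varrho/4$. If a strand has a vertex at distance at least $\varrho/4$ from its starting point, the displacement to this vertex is outside $\calY$. By Lemma~\ref{lem:switch}(ii),(iii) and \eqref{eq:tilt}, pairs containing such a strand contribute $O(e^{-c\varrho})$ to either kernel.

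In any other pair, the strands $P',P''$ are at distance at least $\varrho/2$ and have $O(\varrho^d)$ vertices. By \eqref{eq:zeta}, on every slab, $\log\zeta$ is additive over the two strands up to $O(e^{-c\varrho})$. Hence $\W(P'\cup P'')=\W(P')\W(P'')(1+O(e^{-c\varrho}))$, and each $\Phi_{ij}$ is additive up to $O(e^{-c\varrho})$. The links of $P'\cup P''$ thus differ in total variation by $O(\ell^2e^{-c\varrho})$ from the union of independent links for $P'$ and $P''$. Also, a level is a bottleneck of the union exactly when it is one for both strands. Since $u_\ell\le C$, we obtain $|K_\ell-K^0_\ell|\le Ce^{-c\varrho}$ whenever $\ell\le\delta\varrho/4$.

Translating the second strand does not change $K^0$. Sending it to infinity proves the bound on $K^0$. Then $|K_\ell-K_\ell^0|\le Ce^{-c\varrho}$ holds for $\ell>\delta\varrho/4$ as well. A geometric mean of the two estimates completes the proof.
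\end{proof}

\subsection{The two-strand propagator}\label{sec:prop}

We keep the relative position and transform the center of mass. For $r,r'\in\Z^D\setminus\{0\}$, set
\[
\hat U_n(\theta)(r,r')=\sum_{z'-z=r'}U_n\bigl((0,r),(z,z')\bigr)e^{\theta\cdot(z+z'-r)},\qquad R(s,\theta)=\sum_{n\ge0}e^{-sn}\hat U_n(\theta).
\]
Define $\hat K(s,\theta)$ and $\hat K^0(s,\theta)$ by the same double transform, as kernels on $\Z^D\setminus\{0\}$. For large $\Re s$ we have $R=(1-\hat K)^{-1}$, and we put
\[
R^1=(1-\hat K^0)^{-1},\qquad\Pi=\hat K-\hat K^0 .
\]
Thus $R^1$ describes two independent walks, killed when they coincide at a common cut. By Lemma~\ref{lem:two}, $\Pi$ is holomorphic and $|\Pi(r,r')|\le Ce^{-c(\norm r+\norm{r'})}$ for $\Re s>-c$ and $\norm{\Re\theta}<c$.

Exchanging the strands shows that all these kernels commute with $r\mapsto-r$. We let them act on \emph{even} functions only. Fix a small $b>0$, and let $\calB_-$ and $\calB_+$ be the spaces of even functions on $\Z^D\setminus\{0\}$ with the norms $\sum_re^{b\norm r}|\psi(r)|$ and $\sup_re^{-b\norm r}|\psi(r)|$ respectively. Then $\calB_+$ is the dual of $\calB_-$ for the pairing $(\psi,\psi')=\sum_r\psi(r)\psi'(r)$. We regard $R,R^1,\hat U_n$ as operators $\calB_-\to\calB_+$, and $\Pi$ as an operator $\calB_+\to\calB_-$.

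Let $\bbT=[-\pi/2,\pi/2]^D$. For $\theta\in i\bbT$, the bounds \eqref{eq:apriori} show that the series in $e^{-s}$ defining $R$ and $R^1$ converge for $\Re s>0$. By analytic continuation from large $\Re s$, they satisfy there
\begin{equation}\label{eq:res}
R=R^1+R^1\Pi R=R^1+R\,\Pi R^1 .
\end{equation}
The operator $R^1$ is analyzed in Proposition~\ref{pro:App}. The next lemma expresses the absence of a threshold resonance.

\begin{lemma}\label{lem:nores}
$R(s,\theta)$ is bounded in norm, uniformly over $\Re s>0$ and $\theta\in i\bbT$.
\end{lemma}
\begin{proof}
As $U\ge0$, it suffices to take $\theta=0$ and $s\in(0,1]$. Fix $r,r'$ and put $X=\sum_{n\ge1}e^{-sn}\hat U_n(0)(r,r')$. Fix a \emph{connected} polymer $P_*$ inside one layer, with two incoming sources at transverse positions $0,r'$ and two outgoing sources at $0,r$.

Take $j+1$ pairs of strands counted by $X$, with $j\ge1$. Place them one after another, with a translate of $P_*$ between consecutive pairs, and join matching sources by nearest-neighbor edges with current $1$. The result is a connected polymer with four sources. The construction is injective. Indeed, the copies of $P_*$ occupy exactly those layers that are entered through a bottleneck whose two edges are connected within the layer.

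By \eqref{eq:zeta}, $\zeta$ is supermultiplicative on disjoint sets, and each added edge lowers the number of components by at most one. So the weight of the result is at least the product of the weights of the parts, times $\beta J_{\eone}$ for each added edge. On the other hand, a connected polymer belongs to $\Ev_{S'}$ for every pair $S'$ of its sources. Lemma~\ref{lem:switch}(i) therefore yields, for some $c_*=c_*(r,r')>0$,
\[
X^{j+1}(c_*e^{-s})^j\le C\sum_{n\ge1}e^{-sn}\Bigl(\sum_zG_t(n,z)\Bigr)^2<\infty .
\]
Letting $j\to\infty$ gives $X\le e/c_*$. Thus each entry of $R(s,0)$ is bounded on $(0,1]$.

By Proposition~\ref{pro:App}, $R^1(s,0)$ is bounded in norm on $(0,1]$. Write $\Pi=\Pi'+\Pi''$, where $\Pi'$ is the restriction of $\Pi$ to a large finite symmetric set and $\norm{R^1}\norm{\Pi''}\le1/2$. Then $R^2=(1-R^1\Pi'')^{-1}R^1$ is bounded, and \eqref{eq:res} gives
\[
R=R^2+R^2\Pi'R^2+R^2\Pi'R\,\Pi'R^2 .
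\]
The right side involves only finitely many entries of $R$.
\end{proof}

\begin{proposition}\label{pro:U}
There are holomorphic maps $\theta\mapsto h_\theta,h^*_\theta\in\calB_+$ near $0\in\mathbb C^D$, with $h_0$ and $h_0^*$ everywhere positive, such that, uniformly near $0$,
\begin{equation}\label{eq:U}
\hat U_n(\theta)=e^{2n\kappa(\theta)}\,\frac{n^{D/2}}{\Xi(n)}\,\bigl(h_\theta\otimes h_\theta^*+O(\varepsilon_d(n))\bigr).
\end{equation}
Moreover, $\hat U_n(\theta)=O(e^{-cn})$ in a complex neighborhood of any compact subset of $i\bbT\setminus\{0\}$.
\end{proposition}
\begin{proof}
We use the variable $\lambda=s-2\kappa(\theta)$, the function $\Upsilon$ and the notion of an admissible function from Appendix~\ref{app:RW}.

By \eqref{eq:res}, the operator $1-R^1\Pi$ on $\calB_+$ has inverse $1+R\Pi$ when $\Re s>0$ and $\theta\in i\bbT$. These inverses are uniformly bounded, by Lemma~\ref{lem:nores}. A norm limit of operators with uniformly bounded inverses is invertible. By Proposition~\ref{pro:App}, $1-R^1\Pi$ is therefore invertible for $\Re s=0$ as well, including at $(s,\theta)=(0,0)$.

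The formula $R=(1-R^1\Pi)^{-1}R^1$ now continues $R$ holomorphically across $\Re s=0$, away from $(0,0)$ and its $2\pi i$-translates in $s$. It also shows that $R$ is admissible near $(0,0)$. The coefficient of $\Upsilon$ is
\[
R_1(\theta)=(1+R\Pi)\,R^1_1(\theta)\,(1+\Pi R)\big|_{\lambda=0}.
\]
The outer factors are invertible, and $R^1_1=\mathfrak c\,\mathfrak a\otimes\mathfrak a$. Hence $R_1(\theta)=h_\theta\otimes h^*_\theta$, with $h,h^*$ holomorphic and nonzero at $0$.

We extract the coefficients as in singularity analysis \cite{FO}. In
\[
\hat U_n(\theta)=\frac1{2\pi i}\int_{1-i\pi}^{1+i\pi}e^{sn}R(s,\theta)\,ds,
\]
move the contour to $\Re s=-c$. The horizontal parts cancel by periodicity. For $\theta$ away from $0$, compactness gives the exponential bound. For $\theta$ near $0$, there remains, up to $O(e^{-cn})$, an integral around the slit $\lambda=-v$, $v\ge0$.

The holomorphic part of $R$ does not contribute to it. The jump of $\Upsilon$ across the slit is a nonzero constant times
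\[
v^{1/2}\quad(D=1),\qquad(\log^2v+\pi^2)^{-1}\quad(D=2),\qquad v^{D/2-1}\quad(D\ge3).
\]
Its integral against $e^{-nv}$ is a nonzero constant times $n^{D/2}\Xi(n)^{-1}(1+O(\varepsilon_d(n)))$. The jump of $\Upsilon^2$ and the remainder in \eqref{eq:adm} are smaller than the jump of $\Upsilon$ by a factor $O(v)$ for odd $D$, $O(1/|\log v|)$ for $D=2$, and $O(v|\log v|)$ for even $D\ge4$. Absorbing the constant into $h^*$ proves \eqref{eq:U}.

For positivity, put $\bar U_n(r,r')=\hat U_n(0)(r,r')+\hat U_n(0)(r,-r')\ge0$. Then $\Xi(n)n^{-D/2}\bar U_n(r,r')\to2h_0(r)h_0^*(r')$, and this limit is nonzero for some pair $(r_1,r_1')$. Every $r\neq0$ can be joined to $r_1$ or to $-r_1$ by a nearest-neighbor path in $\Z^D\setminus\{0\}$. Thus $\bar U_1(r,r_1)>0$, and likewise $\bar U_1(r_1',r')>0$. By \eqref{eq:renewal}, $\bar U_{n+2}(r,r')\ge c(r,r')\bar U_n(r_1,r_1')$. So all the limits are positive, and we can normalize $h_0,h_0^*$ to be positive.
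\end{proof}

\subsection{Proof of the asymptotics}\label{sec:end}

We first justify \eqref{eq:H}. We claim that if $t\in\partial\calW\cap\calD$ and $t_i\ne0$, then $t'=t-t_i\vec e_i\in\operatorname{int}\calW$. Use induction on the number of nonzero coordinates of $t$. If there is only one, then $t'=0$. In general, $t'$ is the midpoint of $t$ and a reflection of $t$, so $t'\in\calW\cap\calD$. Suppose that $t'\in\partial\calW$. By induction, \eqref{eq:H} holds at $t'$ after permuting and reflecting the axes, which preserves our assumptions on $J$. By Lemma~\ref{lem:one}(i), $t'$ is then an extreme point of $\calW$, a contradiction.

Now let $\uvec\in\calU$, and take $t\in\partial\calW\cap\calD$ with $t\cdot\uvec=\xi(\uvec)$. Choose the axes so that \eqref{eq:H} holds. By Lemma~\ref{lem:one}(i), $\uvec$ is a positive multiple of $(1,\nabla\kappa(0))$. For $x=(n,x^\perp)$ with $\hat x$ close to $\uvec$, the equation $\nabla\kappa(\vartheta)=x^\perp/n$ has a small real solution $\vartheta$, analytic in $\hat x$. The point $t+(-\kappa(\vartheta),\vartheta)\in\partial\calW\cap\calD$ has outer normal $\hat x$. Hence $\calU$ is open, and
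\begin{equation}\label{eq:xi}
\xi(x)=t\cdot x-n\kappa(\vartheta)+\vartheta\cdot x^\perp .
\end{equation}

Take $r_0$ with $A,B\subset[-r_0,r_0]^d$. By Lemma~\ref{lem:switch}(i), the covariance is the weight of $\calP_{A\cup(B+x)}\setminus\Ev_A$. Such a polymer has at least two components containing an odd number of points of $A$. Separating one of them from the rest writes it as a disjoint union of two polymers with sources of type $(0,x)$. By Proposition~\ref{pro:gap}, the decorated polymers without a cut in $[r_0,n-r_0)$ weigh $O(e^{-2t\cdot x-cn})$.

If there is a cut, there are exactly two such components, and each contains one edge of each cut. Decompose at the first and last cuts in $[r_0,n-r_0)$. By parity, the part between them is a pair of disjoint strands, possibly of length zero.

A \emph{left piece} is a decorated polymer in $\{x_1\le k\}$, $k\ge r_0$, with sources $A,(k,y),(k,y')$, in which the last two sources are not connected and there is no cut in $[r_0,k)$. Let $\mathsf L_k(\by)$ be the weight of these pieces, multiplied by $e^{t\cdot(2k,y+y')}$. Right pieces for $B$ are defined symmetrically, in $\{x_1>-k\}$ with $k>r_0$, and with extra sources $(1-k,y),(1-k,y')$. Let $\mathsf L'_k(\by)$ be their weight, multiplied by $(\beta J_{\eone})^2e^{t\cdot(2k,-y-y')}$. Both functions are symmetric in $y,y'$, and both are at most $Ce^{-c(k+\norm y+\norm{y'})}$ by Proposition~\ref{pro:gap}. Any left piece, pair of disjoint strands and right piece with matching ends can be glued. Therefore $e^{2t\cdot x}\cov(\sigma_A,\sigma_{B+x})=\mathsf C_n(x^\perp)+O(e^{-cn})$, where
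\[
\mathsf C_n(w)=\frac12\sum_{k+j+k'=n}\ \sum_{\by,\bz}\mathsf L_k(\by)\,U_j(\by,\bz)\,\mathsf L'_{k'}\bigl(\bz-(w,w)\bigr).
\]
The factor $\frac12$ accounts for the ordering of the strands.

Define even functions of $r$ by
\[
\hat{\mathsf L}_k(\theta)(r)=\sum_{y'-y=r}\mathsf L_k(\by)e^{\theta\cdot(y+y')},\qquad
\hat{\mathsf L}'_k(\theta)(r)=\sum_{y'-y=r}\mathsf L'_k(\by)e^{-\theta\cdot(y+y')}.
\]
For small $b$ and $\Re\theta$, their norms in $\calB_-$ are $O(e^{-ck})$, and
\[
\hat{\mathsf C}_n(\theta):=\sum_w\mathsf C_n(w)e^{2\theta\cdot w}=\frac12\sum_{k+j+k'=n}\bigl(\hat{\mathsf L}_k(\theta),\hat U_j(\theta)\hat{\mathsf L}'_{k'}(\theta)\bigr).
\]
By Proposition~\ref{pro:U}, this is $O(e^{-cn})$ near compact subsets of $i\bbT\setminus\{0\}$. Near $0$ it equals
\[
\tfrac12e^{2n\kappa(\theta)}n^{D/2}\Xi(n)^{-1}\bigl(H_A(\theta)H^*_B(\theta)+O(\varepsilon_d(n))\bigr),
\]
with the holomorphic functions
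\[
H_A(\theta)=\sum_ke^{-2k\kappa(\theta)}\bigl(\hat{\mathsf L}_k(\theta),h_\theta\bigr),\qquad H_B^*(\theta)=\sum_ke^{-2k\kappa(\theta)}\bigl(\hat{\mathsf L}'_k(\theta),h^*_\theta\bigr).
\]

There is at least one left piece with $k=r_0$. Join a point of $A$ with maximal first coordinate to layer $r_0$ by a straight path. The complement of this path in $[-r_0-1,r_0]\times[-r_0-1,r_0+1]^D$ is connected, and a spanning tree of it can carry the other sources. Hence $H_A(0)>0$, and similarly $H_B^*(0)>0$.

Fourier inversion gives
\[
\mathsf C_n(x^\perp)=\pi^{-D}\int_{\bbT}\hat{\mathsf C}_n(\vartheta+i\varphi)\,e^{-2(\vartheta+i\varphi)\cdot x^\perp}d\varphi .
\]
By the choice of $\vartheta$, the phase has a nondegenerate critical point at $\varphi=0$. Laplace's method, whose relative error is $O(1/n)$, and \eqref{eq:xi} give, uniformly for $\hat x$ near $\uvec$,
\[
\cov(\sigma_A,\sigma_{B+x})=\frac{H_A(\vartheta)H^*_B(\vartheta)}{2\sqrt{\pi^D\det\nabla^2\kappa(\vartheta)}}\;\frac{e^{-2\xi(x)}}{\Xi(n)}\,\bigl(1+O(\varepsilon_d(n))\bigr).
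\]
Moreover, $\Xi(n)=\hat x_1^{\max(2,D)}\,\Xi(\norm x)(1+O(\varepsilon_d(n)))$. By compactness, the asserted asymptotics holds with a positive analytic amplitude $C_{\hat x}(A,B)$, which has rank one as a function of $(A,B)$.

Translation invariance and the symmetry $x\mapsto-x$ give $C_\uvec(A,B)=C_{-\uvec}(B,A)=C_\uvec(-B,-A)$. Put $\Psi_A(\uvec)=C_\uvec(A,-A)^{1/2}$. Then
\begin{align*}
\Psi_A(\uvec)^2\Psi_B(-\uvec)^2&=C_\uvec(A,-A)\,C_\uvec(-B,B)\\
&=C_\uvec(A,B)\,C_\uvec(-B,-A)=C_\uvec(A,B)^2 .
\end{align*}
This proves Theorem~\ref{thm:main}.\qed

\appendix

\section{Random walk estimates}\label{app:RW}

This appendix concerns two independent walks, and uses only the results of Section~\ref{sec:RW}. Set $\lambda=s-2\kappa(\theta)$. For small $\lambda\notin(-\infty,0]$, define
\[
g_D(\lambda)=\begin{cases}\lambda^{D/2-1}&D\text{ odd},\\\lambda^{D/2-1}\log\lambda&D\text{ even},\end{cases}
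\qquad
\Upsilon(\lambda)=\begin{cases}1/g_D(\lambda)&D\le2,\\g_D(\lambda)&D\ge3.\end{cases}
\]
Thus $\Upsilon\to0$ as $\lambda\to0$. A Banach-space valued function $X$, holomorphic for small $(\lambda,\theta)$ with $\lambda\notin(-\infty,0]$, is \emph{admissible} if
\begin{equation}\label{eq:adm}
X=X_0(\lambda,\theta)+\Upsilon X_1(\theta)+\Upsilon^2X_2(\theta)+O\bigl(|\Upsilon|^3+|\lambda\Upsilon|\bigr),
\end{equation}
with $X_0,X_1,X_2$ holomorphic in a full neighborhood of the origin. Products of admissible functions are admissible, with $(XY)_1=X_1Y_0+X_0Y_1$ evaluated at $\lambda=0$. By the Neumann series, $X^{-1}$ is admissible if $X_0(0,0)$ is invertible.

\begin{proposition}\label{pro:App}
The operator $R^1:\calB_-\to\calB_+$ extends holomorphically near every $(s,\theta)\ne(0,0)$ with $\Re s\ge0$, $|\Im s|\le\pi$ and $\theta\in i\bbT$. Near $(0,0)$ it extends to an admissible function, and $R^1_1(\theta)=\mathfrak c(\theta)\,\mathfrak a_\theta\otimes\mathfrak a_\theta$. Here $\mathfrak c(\theta)\in\mathbb C$ and $\mathfrak a_\theta\in\calB_+$ are holomorphic in $\theta$ and nonzero at $\theta=0$.
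\end{proposition}

The proof takes up the rest of the appendix.

\subsection*{The walk without killing}
The symbol of $K^0$ is
\[
\Sigma(s,\theta,\varphi)=\sum_{\ell,z,z'}K^0_\ell\bigl((0,0),(z,z')\bigr)e^{-s\ell+\theta\cdot(z+z')+i\varphi\cdot(z-z')},
\]
which is even in $\varphi$. By \eqref{eq:renewal}, the Green function of the relative position, without killing, is
\begin{equation}\label{eq:R0}
R^0(r)=\int\frac{\cos(\varphi\cdot r)}{1-\Sigma}\,\frac{d\varphi}{(2\pi)^D}=\sum_{n\ge0}e^{-sn}\int\hat u_n(\theta+i\varphi)\,\hat u_n(\theta-i\varphi)\cos(\varphi\cdot r)\frac{d\varphi}{(2\pi)^D},
\end{equation}
the integrals being over $[-\pi,\pi]^D$. Decomposing at the first visit to $0$ gives
\begin{equation}\label{eq:R1}
R^1(r,r')=R^0(r-r')-\frac{R^0(r)R^0(r')}{R^0(0)}.
\end{equation}
Let $(s,\theta)\neq(0,0)$ be as in the proposition. Then $|\Sigma|\le1$, because $K^0$ is the law of the first common renewal of two independent $p$-walks. Also $\Sigma\ne1$, because $K^0_1=p_1\otimes p_1$ is everywhere positive. So $R^0(r)$ is holomorphic near $(s,\theta)$ and bounded uniformly in $r$, and $\Re R^0(0)\ge\frac12$ at that point. This proves the first assertion.

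\subsection*{The singularity of $R^0$}
We show that, near the origin,
\begin{equation}\label{eq:sing}
R^0(r)=\mathsf A(\lambda,\theta;r)+g_D(\lambda)\,\mathsf B(\lambda,\theta;r),
\end{equation}
where $\mathsf A,\mathsf B$ are holomorphic in $(\lambda,\theta)$ and $O(e^{b\norm r})$, and moreover:
\begin{enumerate}
\item[(1)] $\mathsf B(0,\theta;r)$ does not depend on $r$ and is nonzero at $\theta=0$;
\item[(2)] if $D=1$, then $\partial_\lambda\mathsf B(0,\theta;r)$ is an affine function of $r^2$.
\end{enumerate}

By Taylor's formula, $2\kappa(\theta)-\kappa(\theta+i\varphi)-\kappa(\theta-i\varphi)=\varphi\cdot\mathsf H\varphi$, where
\[
\mathsf H=\int_{-1}^1(1-|v|)\,\nabla^2\kappa(\theta+iv\varphi)\,dv.
\]
The holomorphic change of variables $\eta=\mathsf H^{1/2}\varphi$ turns this expression into $\eta\cdot\eta$. Its inverse $\varphi(\eta,\theta)$ is odd in $\eta$, and is real when $\eta$ is real and $\theta=0$. Fix a small $\varrho>0$ such that $\norm{\varphi(\eta,\theta)}\le b$ for complex $\norm\eta\le2\varrho$. Take $\theta$ small compared with $\varrho$.

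By Lemma~\ref{lem:one}(ii), we may restrict the $n$th integral in \eqref{eq:R0} to the image of the real ball $\{\norm\eta\le\varrho\}$ under $\varphi(\cdot,0)$, and replace $\hat u_n$ by $\alpha e^{n\kappa}$. The error is $O(e^{-cn})$. The integrand is now a holomorphic $D$-form. Apply Stokes' theorem to the homotopy $\varphi(\eta,v\theta)$, $0\le v\le1$. On the lateral boundary $\Re(\varphi\cdot\mathsf H\varphi)\ge\varrho^2/2$, so the $n$th integral equals
\[
e^{2n\kappa(\theta)}\int_{\norm\eta\le\varrho}e^{-n\norm\eta^2}\mathsf F(\eta,\theta;r)\,d\eta+O\bigl(e^{-cn+b\norm r}\bigr),
\]
where, with $\varphi=\varphi(\eta,\theta)$,
\[
\mathsf F=(2\pi)^{-D}\alpha(\theta+i\varphi)\,\alpha(\theta-i\varphi)\cos(\varphi\cdot r)\det\partial_\eta\varphi .
\]
The errors are holomorphic in $\theta$, so their sum against $e^{-sn}$ is holomorphic near the origin.

The integral of $\mathsf F(v\omega,\theta;r)$ over unit vectors $\omega$ is an even holomorphic function of $v$. Denote it by $\bar{\mathsf F}(v^2)$. Since $(1-e^{-z})^{-1}-z^{-1}$ is holomorphic near $0$, we get, modulo holomorphic functions of size $O(e^{b\norm r})$,
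\[
R^0(r)\equiv\int_0^\varrho\frac{\bar{\mathsf F}(v^2)\,v^{D-1}}{\lambda+v^2}\,dv\equiv\bar{\mathsf F}(-\lambda)\int_0^\varrho\frac{v^{D-1}}{\lambda+v^2}\,dv\equiv c_D\,\bar{\mathsf F}(-\lambda)\,g_D(\lambda),
\]
with $c_D\ne0$. In the last step, polynomial division reduces the integral to the elementary cases $D=1,2$. This proves \eqref{eq:sing}, with $\mathsf B=c_D\bar{\mathsf F}(-\lambda)$. Properties (1) and (2) follow by expanding $\mathsf F$ to second order at $\eta=0$.

\subsection*{The singularity of $R^1$}
Put $\mathsf a(r)=R^0(0)-R^0(r)$. Then \eqref{eq:R1} becomes
\[
R^1(r,r')=\mathsf a(r)+\mathsf a(r')-\mathsf a(r-r')-\frac{\mathsf a(r)\,\mathsf a(r')}{R^0(0)}.
\]
By (1), $\mathsf a$ is a holomorphic function plus $\lambda g_D(\lambda)$ times another. It is thus admissible, and $\mathsf a_1=0$ if $D\ge2$. If $D=1$, then $\mathsf a_1(r)$ is a multiple of $r^2$, by (2). The first three terms then contribute to $R^1_1$ a multiple of the kernel $rr'$, which annihilates even functions. So in every dimension only the last term contributes to $R^1_1$.

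If $D\le2$, then $1/R^0(0)=\Upsilon/(\mathsf B+\Upsilon\mathsf A)$ is admissible and vanishes at $\lambda=0$. In particular, $\mathsf a_1$ does not contribute through the last term. If $D\ge3$, then $R^0(0)=\mathsf A+\Upsilon\mathsf B$ has a limit at least $1$ at the origin, so its reciprocal is again admissible. In both cases, (1) shows that the coefficient of $\Upsilon$ in $1/R^0(0)$ is nonzero at $\theta=0$. Call it $-\mathfrak c(\theta)$, and let $\mathfrak a_\theta$ be the value of $\mathsf a$ at $\lambda=0$. Then $R^1$ is admissible and $R^1_1=\mathfrak c\,\mathfrak a\otimes\mathfrak a$.

Finally, $\Sigma(s,0,\varphi)\in(-1,1)$ for $s>0$. By \eqref{eq:R0}, for $r\neq0$,
\[
\mathfrak a_0(r)=\lim_{s\downarrow0}\int\frac{1-\cos(\varphi\cdot r)}{1-\Sigma(s,0,\varphi)}\,\frac{d\varphi}{(2\pi)^D}\ge\frac12 .
\]
This completes the proof of Proposition~\ref{pro:App}.\qed

\end{document}
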